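# The round complexity of decentralized optimization and PCA for arbitrary protocols

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known lower bounds on the number of communication rounds in decentralized optimization restrict what agents may compute or send. We prove lower bounds that hold for all randomized protocols, subject only to a bound on the number of transmitted bits. On every network of diameter $D$, in sufficiently high dimension $n$, the round complexity is

- $\Theta(D\gamma^{-1/2}\log(n/\varepsilon))$ for the leading principal component with eigengap $\gamma$;
- $\Theta(D\sqrt\kappa\log(1/\varepsilon))$ for strongly convex minimization with condition number $\kappa$;
- $\Theta(DL\Delta/\varepsilon^2)$ for an $\varepsilon$-stationary point on the Stiefel manifold, with smoothness $L$ and initial gap $\Delta$.

For PCA and convex quadratics, the lower bounds allow nearly $n^2$ bits, which is almost enough to transmit the data. For general smooth objectives they allow exponentially many bits. The convex results answer a question of Arjevani and Shamir (2015).

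## 1. Introduction

A network of $N$ agents wants to minimize $f=\frac1N\sum_i f_i$, where only agent $i$ knows $f_i$. Wang and Liu [1] study this problem on the Stiefel manifold $\mathrm{St}(n,p)=\{X\in\mathbb R^{n\times p}:X^\top X=I\}$, with principal component analysis (PCA) as the leading example. Their aim is to save communication rounds, and their method reaches an $\varepsilon$-stationary point in $O(\varepsilon^{-2})$ rounds. Many other algorithms pursue the same aim, for example [2–4]. We determine how few rounds any method can use.

### 1.1 Previous results

**Restricted algorithms.** Arjevani and Shamir [5] proved an $\Omega(\sqrt\kappa\log(1/\varepsilon))$ round lower bound, and analogues for other convex classes, under a linear-span assumption. Scaman et al. [6] added the dependence on the network. Sun and Hong [7] and Lu and De Sa [8] treated unconstrained nonconvex problems in similarly restricted models. Recent lower bounds still assume linear spans or the exchange of oracle responses [9, 10]. For PCA, Simchowitz, El Alaoui and Recht [11] proved that $\Omega(\gamma^{-1/2}\log n)$ matrix–vector queries are needed. None of these models covers an agent that examines all its data and sends an arbitrary sketch of it.

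**Unrestricted algorithms.** There are lower bounds on the total number of bits [12–14]. For fixed conditioning and accuracy, these do not exclude a small number of rounds with messages of $n\,\mathrm{polylog}\,n$ bits. There are also $\Omega(n^2)$-bit lower bounds for a single round, for quadratics [5] and for finding a vector nearly orthogonal to two random subspaces [15]. The first open question in [5] asks for "assumption-free lower bounds for algorithms with multiple rounds of communication". To my knowledge it has remained open.

### 1.2 The model

The agents are the vertices of a connected graph. A **$(T,C)$-protocol** runs for $T\ge1$ synchronous rounds, in which agents send bit strings to their neighbours. Message lengths are fixed in advance, and their total is at most the integer $C\ge2$.

A message is an arbitrary measurable function of the sender's entire input, the messages it has received, and a shared random seed. At the end, one designated agent gives an output, computed in the same way. Local computation is free.

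Fix any two disjoint sets of agents $V_A,V_B$, each of size $\alpha N/2$, at graph distance $D$. Put
$$t=\lceil T/D\rceil .$$
On every graph we may take two single agents, with $D$ equal to the diameter.

We normalize the local smoothness constants by $\frac1N\sum_iL_i\le L$. Our instances also satisfy $\max_iL_i\le L/\alpha$. Two cases recover the usual uniform normalization:

- The complete graph with $N$ even allows $\alpha=D=1$. This is the setting of [5].
- Paths and cycles allow $\alpha\asymp1$ and $D\asymp N\asymp(1-\lambda)^{-1/2}$, where $1-\lambda$ is the spectral gap of the lazy Metropolis mixing matrix.

The letters $c,K$ denote positive absolute constants that may change from line to line. Logarithms are natural, and $|\cdot|$ is the Euclidean or Frobenius norm.

### 1.3 Results

In **PCA with gap $\gamma$**, agent $i$ holds an $n\times n$ matrix $Q_i\succeq0$. The average $Q$ satisfies $\lambda_1(Q)=1$ and $\lambda_2(Q)\le1-\gamma$. A protocol has *accuracy $\varepsilon$* if, on every such input, with probability at least $2/3$ it outputs a unit vector $\hat v$ with $\sin\angle(\hat v,v)\le\varepsilon$. Here $v$ is the top eigenvector of $Q$.

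**Theorem 1 (PCA).** Let $1/n\le\gamma\le10^{-4}$, and let a $(T,C)$-protocol have accuracy $\varepsilon\le1/2$. Then:

(a) $\displaystyle t\ge\frac1{48\sqrt\gamma}\log\frac{\sqrt\gamma\,n^2}{3C}$.

(b) If $C\le cn^2/t^3$, then $\varepsilon\ge\frac12(1-2\sqrt\gamma)^{t+2}$.

To combine the two parts, fix $\delta\in(0,1/2]$. Suppose that $n$ is large, $C\le n^{2-\delta}$, and $k_*:=\gamma^{-1/2}\log(n/\varepsilon)\le n^{\delta/4}$. Either $t\ge k_*$ or both parts apply. In either case
$$T\ge c\,\delta\,D\,\gamma^{-1/2}\log(n/\varepsilon).$$

**Theorem 2 (convex optimization).** Let $L>\mu>0$ and $\kappa=L/\mu$. Write $q(\kappa)=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}$. Consider $\mu$-strongly convex, $L_i$-smooth functions $f_i$ on $\mathbb R^n$, and let $w^*$ minimize $f$. Every $(T,C)$-protocol, with output $\hat w$, satisfies the following.

(a) If $C\le cn^2/t^3$, there is a *quadratic* instance with $w^*\neq0$ on which, with probability at least $3/4$,
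$$|\hat w-w^*|\ge\tfrac12\,q(\kappa)^{t+1}|w^*|.$$

(b) If $n\ge K\kappa t\log(tC)$, there is an instance with $w^*\ne0$ on which, with probability at least $3/4$,
$$|\hat w-w^*|\ge\tfrac16\,q\big(\tfrac{\kappa+3}4\big)^{t+1}|w^*|.$$

The base $q(\kappa)$ in (a) is exactly that of Chebyshev iteration. Corollary 9 derives the other multi-round bounds of [5], also without their structural assumption.

For $X\in\mathrm{St}(n,p)$, let $\operatorname{grad}f(X)=\nabla f(X)-X\operatorname{sym}(X^\top\nabla f(X))$, as in [1].

**Theorem 3 (Stiefel manifold).** Let $1\le p\le n$, $0<\Delta\le L$, and $n\ge Kt^2\log(tC)$. Fix $X_0\in\mathrm{St}(n,p)$. For every $(T,C)$-protocol with output $\hat X\in\mathrm{St}(n,p)$, there are $C^\infty$ functions $f_i$ such that:

- $\nabla f_i$ is $L_i$-Lipschitz on $\mathbb R^{n\times p}$, and $|\nabla f_i|\le L_i$ on $\mathrm{St}(n,p)$;
- $f(X_0)-\min_{\mathrm{St}(n,p)}f\le\Delta$;
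- with probability at least $3/4$, $\;|\operatorname{grad}f(\hat X)|\ge c\sqrt{L\Delta/t}$.

Thus the $\varepsilon^{-2}$ rate of [1] cannot be improved, even with messages of length exponential in $n$.

These lower bounds are the new results. Section 7 recalls the classical methods that match them. The theorems are worst-case statements in high dimension, and I do not claim that the powers of $t$ in their hypotheses are optimal.

## 2. Reduction to two parties

In each construction, Alice holds a random function $\varphi_A$, Bob holds a random function $\varphi_B$, and $\varphi_0$ is fixed. We give $\varphi_0+\varphi_P/\alpha$ to each agent of $V_P$, for $P\in\{A,B\}$, and give $\varphi_0$ to all other agents. Then
$$f=\varphi_0+\tfrac12(\varphi_A+\varphi_B).$$
For PCA we distribute matrices $Q_A,Q_B$ in the same way, with fixed part zero.

Our input distributions depend only on the problem parameters, $t$ and $C$. By conditioning on the seed and averaging, it suffices to analyse deterministic protocols on these distributions.

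**Lemma 4.** A deterministic $(T,C)$-protocol yields a two-party protocol with $t$ phases and transcripts $\Pi_s=(\Pi_{s-1},Z_s^A,Z_s^B)$, where $\Pi_0$ is empty. Each $Z_s^P$ is a function of $P$'s input and $\Pi_{s-1}$. The entropy of $\Pi_t$ is at most $C$, and the output is a function of $\Pi_t$ and one party's input.

*Proof.* Divide time into phases of $D$ rounds. Let $Z_s^P$ consist of all messages sent by $V_P$ in phase $s$. The remaining agents have fixed inputs, so $\Pi_s$ determines every message of the first $s$ phases.

By induction on $r$, an agent at distance at least $r$ from $V_B$ sends, in the first $r$ rounds of phase $s$, only messages determined by Alice's input and $\Pi_{s-1}$. Taking $r=D$ proves the claim for $Z_s^A$. The claim for $Z_s^B$ is symmetric, and the other claims are immediate. ∎

We use the standard **rectangle property**. Suppose the two inputs are independent given some information. Reveal, in addition, a function of that information and one input. Then the inputs remain conditionally independent, and the conditional law of the other input does not change.

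We also use the spherical cap bound: for $x$ uniform on $S^{m-1}$, a unit vector $u$, and $0\le a\le1/2$,
$$\Pr[\langle u,x\rangle\ge a]\le e^{-ma^2/2}.\tag{1}$$

## 3. Proof of Theorem 1(a)

We plant a common vector in two random subspaces of dimension slightly below $n/2$. We then show that, up to an additive term, each phase multiplies the information about this vector by at most $1+O(\sqrt\gamma)$.

### 3.1 An entropy inequality for random subspaces

Let $\omega_j$ be the volume of the unit ball of $\mathbb R^j$. Let $dE$ be the invariant probability measure on $r$-dimensional subspaces of $\mathbb R^n$, where $1\le r<n$. The Busemann–Straus–Grinberg inequality [16, 17], in its form for bounded Borel sets $B$ [18], states that
$$\int\operatorname{vol}_r(B\cap E)^n\,dE\le\frac{\omega_r^n}{\omega_n^r}\operatorname{vol}_n(B)^r.\tag{2}$$

**Lemma 5.** Let $E$ be a uniformly random $r$-dimensional subspace, and let $v$ be uniform on its unit sphere. For every finite-valued random variable $Z$, jointly distributed with $(E,v)$,
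$$\frac rn\,I(v;Z)\le I(v;Z\mid E)+\frac1n\,I(E;Z).$$

*Proof.* Let $h_z$ be the density of $v$ given $Z=z$, relative to the uniform measure on $S^{n-1}$. It is bounded. Let $\sigma_E$ be the uniform measure on the unit sphere of $E$, and put
$$J_z(E)=\int h_z^{r/n}\,d\sigma_E .$$
The set $B=\{su:u\in S^{n-1},\ 0\le s\le h_z(u)^{1/n}\}$ has volume $\omega_n$, and $\operatorname{vol}_r(B\cap E)=\omega_rJ_z(E)$. So (2) gives $\int J_z(E)^n\,dE\le1$.

Now apply the Gibbs inequality $\mathbb E_\nu\log h\le\mathrm{KL}(\nu\|\eta)+\log\mathbb E_\eta h$ twice. For the law of $v$ given $(E,Z)$, it gives
$$\frac rnI(v;Z)=\mathbb E\log h_Z(v)^{r/n}\le I(v;Z\mid E)+\mathbb E\log J_Z(E).$$
For the law of $E$ given $Z$, it gives $\mathbb E\log J_Z(E)^n\le I(E;Z)$. Combining the two proves the lemma. ∎

### 3.2 The instance

Put $r=\lfloor(1-17\sqrt\gamma)n/2\rfloor$ and $g=n-2r$. The assumptions on $\gamma$ imply
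$$n\ge10^4,\qquad 17\sqrt\gamma\,n\le g\le19\sqrt\gamma\,n,\qquad r\ge0.4n.$$

Choose $v$ uniformly on $S^{n-1}$. Given $v$, choose independent uniformly random $r$-dimensional subspaces $E_A,E_B$ containing $v$. Let $Q_P$ be the orthogonal projection onto $E_P$. By rotation invariance, each pair $(E_P,v)$ has the law in Lemma 5.

The matrix $Q=(Q_A+Q_B)/2$ has eigenvalue $1$ at $v$. Its largest eigenvalue on $v^\perp$ is $(1+\cos\vartheta)/2$, where $\vartheta$ is the smallest principal angle between $E_A\cap v^\perp$ and $E_B\cap v^\perp$.

Represent $E_B\cap v^\perp$ as the range of an $(n-1)\times(r-1)$ standard Gaussian matrix $G$. Its component orthogonal to $E_A\cap v^\perp$ is an $(n-r)\times(r-1)$ standard Gaussian matrix $G'$. Hence $\sin\vartheta\ge s_{\min}(G')/s_{\max}(G)$.

Put $a=g/\sqrt{8n}$, so that $a^2\ge36$. The Gaussian singular value bounds [19] show that, with probability at least $1-2e^{-a^2/2}$,
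$$s_{\min}(G')\ge\sqrt{n-r}-\sqrt r-a\ge a,\qquad s_{\max}(G)\le2\sqrt n+a\le3\sqrt n .$$
On this event the eigengap is
$$\frac{1-\cos\vartheta}2\ge\frac{\sin^2\vartheta}4\ge\frac{g^2}{288n^2}\ge\gamma .$$
Therefore, for some fixed seed, the protocol achieves $|\langle\hat v,v\rangle|\ge1/2$ with probability at least $1/2$ under our input distribution.

### 3.3 Growth of information

Let $Z$ be any sequence of messages, each a function of one party's input and the earlier messages. We claim that
$$I(v;Z\mid E_A)+I(v;Z\mid E_B)\le I(v;Z).\tag{3}$$
The argument is the usual comparison of internal and external information [20]. Suppose Bob sends $Y$ after the prefix $Z'$. Then $I(v;Y\mid Z',E_B)=0$. By the rectangle property, $Y$ is independent of $E_A$ given $(v,Z')$, so
$$I(v;Y\mid Z',E_A)=H(Y\mid Z',E_A)-H(Y\mid Z',v)\le I(v;Y\mid Z').$$
Alice's messages are symmetric. Summing with the chain rule proves (3).

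Put $a_s=I(v;\Pi_s\mid E_A)$ and $b_s=I(v;\Pi_s\mid E_B)$. For $Z=(\Pi_{s-1},Z^A_s)$, Lemma 4 gives
$$I(v;Z\mid E_A)=a_{s-1},\qquad I(v;Z\mid E_B)=b_s .$$
By (3) and Lemma 5, applied with $E=E_A$,
$$\frac rn(a_{s-1}+b_s)\le a_{s-1}+\frac Cn .$$
With $\rho=(n-r)/r=1+g/r$, this says $b_s\le\rho a_{s-1}+C/r$. Symmetrically, $a_s\le\rho b_{s-1}+C/r$. Since $a_0=b_0=0$,
$$\max(a_t,b_t)\le\frac Cr\cdot\frac{\rho^t-1}{\rho-1}\le\frac{C\rho^t}g.\tag{4}$$

Say the output is a function of $(\Pi_t,E_A)$; the other case is symmetric. If $v$ were resampled from $\sigma_{E_A}$, then by (1) the event $|\langle\hat v,v\rangle|\ge1/2$ would have probability at most $2e^{-r/8}$. The relative entropy of the true law with respect to the resampled law is $a_t$. Data processing therefore gives
$$a_t\ge\tfrac12(r/8-\log2)-\log2\ge r/20 .$$
With (4), this yields $\rho^t\ge rg/(20C)\ge\sqrt\gamma\,n^2/(3C)$. Finally, $\log\rho\le g/r\le48\sqrt\gamma$. ∎

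**A streaming consequence.** Stream an orthonormal basis of $E_A$, followed by one of $E_B$. An algorithm with $\ell$ passes and $S$ bits of memory gives a two-party protocol with $t=2\ell$ and $C=2\ell S$. So finding the leading principal component of an arbitrarily ordered stream, with relative gap $\gamma$ as in Theorem 1, requires
$$\ell\ge\frac1{96\sqrt\gamma}\log\frac{\sqrt\gamma\,n^2}{6\ell S}.$$

## 4. Pointer chasing in a metric space

The remaining proofs use pointer chasing. We follow the scheme of Nisan and Wigderson [21], which reveals one pointer per round. Pointer chasing was used to obtain a multiplicative diameter factor in [22]. The new ingredient is to measure progress in transport distance, which lets the pointers be vectors and the maps be rotations.

Let $\Omega$ be a compact metric space with a probability measure $\sigma$. Let $W$ be the 1-Wasserstein distance on $\Omega$. If $\nu$ is the law of a random map $U:\Omega\to\Omega$, write $\nu x$ for the law of $Ux$.

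Let $\eta$ be a law on 1-Lipschitz maps such that $\eta x=\sigma$ for all $x$, and
$$\int W(\nu x,\sigma)\,d\sigma(x)\le\theta\sqrt{\mathrm{KL}(\nu\|\eta)}\qquad\text{for all }\nu.\tag{5}$$
Draw $U_1,\dots,U_k$ independently from $\eta$. Alice owns the odd-numbered maps and Bob owns the even-numbered maps. Fix $x_0\in\Omega$ and put $x_j=U_jx_{j-1}$.

**Lemma 6.** Consider a protocol as in Lemma 4. Let $t<j\le k$, and let $Y$ be the input of the party who does not own $U_j$. Then
$$\mathbb E\,W\big(\mathrm{Law}(x_j\mid\Pi_t,Y),\sigma\big)\le\theta\sqrt{kC}.$$

*Proof.* Set $\Pi_s=\Pi_t$ for $s>t$, with empty messages in those phases. Define
$$\mathcal F_s=(\Pi_s,x_1,\dots,x_s),\qquad \pi_s=\mathrm{Law}(x_s\mid\mathcal F_{s-1}),\qquad \nu_s=\mathrm{Law}(U_s\mid\mathcal F_{s-1}).$$
Then $\pi_{s+1}=\nu_{s+1}x_s$. Put $e_s=\mathbb E\,W(\pi_s,\sigma)$, so that $e_1=0$. By the rectangle property, the inputs are independent given any $\mathcal F_s$.

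Suppose Alice owns $U_s$; the other case is symmetric. Pass from $\mathcal F_{s-1}$ to $\mathcal F_s$ in two steps.

1. Reveal $Z_s^B$. This leaves the law of Alice's input unchanged, so $x_s$ still has law $\pi_s$.
2. Reveal $(Z_s^A,x_s)$. This leaves the law of Bob's input unchanged, so $\nu_{s+1}$ is already determined after step 1.

Conditioning on the information available after step 1 gives
$$e_{s+1}=\mathbb E\int W(\nu_{s+1}x,\sigma)\,d\pi_s(x).$$
The integrand is 1-Lipschitz in $x$, because all the maps are 1-Lipschitz. Replacing $\pi_s$ by $\sigma$ therefore changes the integral by at most $W(\pi_s,\sigma)$. By (5) and Jensen's inequality,
$$e_{s+1}\le e_s+\theta\sqrt{I(U_{s+1};\mathcal F_s)}.$$

The maps are independent, and $\mathcal F_s$ is a function of $(\Pi_t,U_1,\dots,U_s)$. Hence
$$\sum_sI(U_{s+1};\mathcal F_s)\le\sum_sI(U_{s+1};\Pi_t\mid U_1,\dots,U_s)\le C.$$
Cauchy–Schwarz gives $e_j\le\theta\sqrt{kC}$.

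Finally, $\mathrm{Law}(x_j\mid\mathcal F_{j-1},Y)=\pi_j$ by conditional independence. Since $j>t$, the transcript $\Pi_t$ is part of $\mathcal F_{j-1}$. The lemma follows from the convexity of $W(\cdot,\sigma)$. ∎

We need two special cases.

**Lemma 7 (rotations).** Let $\Omega=S^{m-1}$ with $m\ge256\sqrt{kC}$, and let the $U_j$ be Haar-distributed on $SO(m)$. Let $w^*$ be a vector whose $j$th block is $a_jx_j$ for $t+2\le j\le k$, with deterministic scalars $a_j$. Then the output $\hat w$ of any protocol as in Lemma 4 satisfies, with probability at least $3/4$,
$$\operatorname{dist}(w^*,\mathbb R\hat w)^2\ge\frac12\sum_{j=t+2}^ka_j^2 .$$

*Proof.* Use the Euclidean distance and the uniform measure on the sphere. In the Hilbert–Schmidt metric, $SO(m)$ has Ricci curvature $(m-2)/4$ [23]. Talagrand's transport inequality on manifolds of positive Ricci curvature [24] then gives a coupling of $U\sim\nu$ and $V\sim\eta$ with
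$$\mathbb E|U-V|^2\le\frac{8\,\mathrm{KL}(\nu\|\eta)}{m-2}.$$
For an independent uniform $x$, we have $\mathbb E|(U-V)x|^2=\mathbb E|U-V|^2/m$. So (5) holds with $\theta=4/m$.

Let $j\ge t+2$, and let $z_j$ be a unit vector parallel to the block $\hat w_j$. If the output party does not own $U_j$, Lemma 6 gives
$$\mathbb E|\langle z_j,x_j\rangle|\le\frac1{\sqrt m}+\frac{4\sqrt{kC}}m\le\frac18 .$$
If it owns $U_j$, write $\langle z_j,x_j\rangle=\langle U_j^\top z_j,x_{j-1}\rangle$ and apply Lemma 6 to $j-1$. The same bound follows.

Now
$$\operatorname{dist}(w^*,\mathbb R\hat w)^2\ge\sum_{j\ge t+2}a_j^2\big(1-\langle z_j,x_j\rangle^2\big).$$
Markov's inequality, applied to $\sum_{j\ge t+2} a_j^2\langle z_j,x_j\rangle^2$, finishes the proof. ∎

**Lemma 8 (tables).** Let $M=128kC$, and let the maps be independent uniformly random functions $g_j:[M]\to[M]$. Put $p_0=1$ and $p_j=g_j(p_{j-1})$. For $t<j\le k$, the party who does not own $g_j$ guesses $p_j$ with probability at most $1/8$.

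*Proof.* Use the discrete metric on $[M]$. Every map is then 1-Lipschitz, and $W$ is total variation distance. Since $\eta$ is a product measure, $\sum_x\mathrm{KL}(\nu x\|\sigma)\le\mathrm{KL}(\nu\|\eta)$. Pinsker's inequality gives (5) with $\theta=(2M)^{-1/2}$. By Lemma 6, the guessing probability is at most $1/M+1/16\le1/8$. ∎

## 5. Accuracy in PCA, and convex optimization

The constructions in this section adapt Nesterov's chain, split between two parties as in [5]. Each scalar coordinate becomes a block in $\mathbb R^m$, and each link applies a private map.

When using rotations, we take $m=\lceil256\sqrt{kC}\rceil$ and at most $2t+4$ blocks. These fit in $\mathbb R^n$ when $C\le cn^2/t^3$.

We use one elementary fact throughout. Among $2h$ consecutive terms of a geometric progression with ratio $q^2<1$, the last $h$ terms carry a fraction
$$\frac{q^{2h}}{1+q^{2h}}\ge\frac{q^{2h}}2\tag{6}$$
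of the sum.

### 5.1 Proof of Theorem 1(b)

Let $k=2t+3$ and $q=1-2\sqrt\gamma$. On $w=(w_0,\dots,w_k)$ define the quadratic forms
$$\Gamma_A(w)=\sum_{j\text{ odd}}|w_j-qU_jw_{j-1}|^2,$$
$$\Gamma_B(w)=|w_0|^2-\langle w_0,x_0\rangle^2+\sum_{j\ge2\text{ even}}|w_j-qU_jw_{j-1}|^2 .$$
Within each form, the terms involve disjoint blocks, so $0\preceq\Gamma_P\preceq2I$. Put $Q_P=I-\Gamma_P/2$, extended by zero on unused coordinates. On the blocks, $Q=I-(\Gamma_A+\Gamma_B)/4$.

Both forms vanish at $w^*=(q^jx_j)_{j=0}^k$. Thus $w^*$ is a top eigenvector, with eigenvalue $1$.

Let $Sw=(0,U_1w_0,\dots,U_kw_{k-1})$, so that $\|S\|\le1$. On the hyperplane $\langle w_0,x_0\rangle=0$,
$$(\Gamma_A+\Gamma_B)(w)=|w-qSw|^2\ge(1-q)^2|w|^2=4\gamma|w|^2 .$$
By Courant–Fischer, $\lambda_2(Q)\le1-\gamma$.

Lemma 7 and (6), with $h=t+2$, give $\sin\angle(\hat v,w^*)\ge q^{t+2}/2$ with probability at least $3/4$. The protocol succeeds with probability at least $2/3$, so $\varepsilon\ge q^{t+2}/2$. ∎

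### 5.2 Proof of Theorem 2(a)

Let $k=2t+2$, $\beta=(L-\mu)/4$ and $q=q(\kappa)$. Then
$$\beta(1-q)^2=\mu q.\tag{7}$$
The variable blocks are $w_1,\dots,w_k$, and $w_0=x_0$ is a constant. Let $\varphi_0=\frac\mu2|w|^2$ on all of $\mathbb R^n$, and let
$$\varphi_A=\beta\sum_{j\text{ odd}}|w_j-U_jw_{j-1}|^2+\beta(1-q)|w_k|^2,\qquad \varphi_B=\beta\sum_{j\ge 2\text{ even}}|w_j-U_jw_{j-1}|^2 .$$
Each $\varphi_P$ is convex and $4\beta$-smooth, because its terms involve disjoint blocks. So the instance is admissible.

Consider the point with $w_j^*=q^jx_j$ and all unused coordinates zero. For every $j$, including $j=k$, the $j$th block of $\nabla f$ at this point is
$$\big[\mu q^j+\beta(2q^j-q^{j-1}-q^{j+1})\big]x_j,\tag{8}$$
which vanishes by (7). Hence $w^*$ is the minimizer. Lemma 7 and (6), with $h=t+1$, give the claim. ∎

**Corollary 9.** Let $C\le cn^2/t^3$. For every $(T,C)$-protocol and each of the following classes, some instance forces the stated error with probability at least $3/4$. Smoothness and Lipschitz constants are averaged over agents, as before.

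1. For $L$-smooth convex functions with $|w^*|\le R$: $\;f(\hat w)-f(w^*)\ge cLR^2/t^2$.
2. For convex functions that are $\Lambda$-Lipschitz on the ball of radius $R$: $\;f(\hat w)-f(w^*)\ge c\Lambda R/t$.
3. For $\mu$-strongly convex functions that are $\Lambda$-Lipschitz on a suitable ball: $\;f(\hat w)-f(w^*)\ge c\Lambda^2/(\mu t^2)$.
4. If $\alpha=1$, for $\mu$-strongly convex quadratics whose Hessians differ by at most $\delta$ in operator norm: $\;|\hat w-w^*|\ge\frac12q(1+\delta/\mu)^{t+1}|w^*|$.

*Proof.* Item 4 is Theorem 2(a) with $L=\mu+\delta$.

For the other items, take $\kappa=(t+2)^2$. Then $q=(t+1)/(t+3)$ and $q^{t+1}\ge e^{-2}$. Rescale $w_0$ so that $|w^*|=R$. By strong convexity, the objective error is at least $c\mu R^2$. This proves item 1.

Write $\varphi_P=\beta|\ell_P(w)|^2$, where $\ell_P$ is affine and its linear part has norm at most $\sqrt2$. Since $|w_k^*|^2\le R^2/k$,
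$$|\ell_P(w^*)|^2\le(q^{-1}-1)^2R^2+(1-q)R^2/k<s_0^2,\qquad s_0:=\frac{3R}{t+1}.$$
In $\varphi_P$, replace the function $s\mapsto s^2$ by its tangent line $2s_0s-s_0^2$ for $s>s_0$. This preserves convexity and changes nothing near $w^*$. The minimizer, the strong convexity and the error bound $c\mu R^2$ are therefore unchanged.

On the ball of radius $R$, the average Lipschitz constant is now at most $\mu R+2\sqrt2\beta s_0\le K\mu tR$. Choosing $\mu$, or respectively $R$, so that $K\mu tR=\Lambda$ gives items 2 and 3. ∎

### 5.3 Proof of Theorem 2(b)

Keep $k=2t+2$, but take $\beta=(L-\mu)/16$ and $q=q(\frac{\kappa+3}4)$. Identity (7) still holds. Use the tables of Lemma 8.

By (1) and a union bound, there are unit vectors $c_1,\dots,c_M\in\mathbb R^m$, with $m\le K\kappa\log M$, such that
$$|\langle c_a,c_b\rangle|\le\xi:=(1-q)/4\qquad(a\ne b).$$
The hypothesis on $n$ leaves room for $k$ blocks of this size.

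We use the smooth convex interpolation theorem [25]. Given finitely many pairs $(z_a,y_a)$, there is a convex $L'$-smooth function with value $0$ and gradient $y_a$ at each $z_a$, provided that
$$\langle y_b,z_b-z_a\rangle\ge\frac{|y_a-y_b|^2}{2L'}\qquad\text{for all }a,b.$$
For link $j$, take
$$z_a=q^{j-1}\big(c_a,\;q\,c_{g_j(a)}\big),\qquad y_a=2\beta(1-q)q^{j-1}\big(c_a,\;-c_{g_j(a)}\big).$$
For $a\ne b$,
$$\langle y_b,z_b-z_a\rangle\ge2\beta(1-q)q^{2j-2}\big[(1-\xi)-q(1+\xi)\big]\ge\beta(1-q)^2q^{2j-2}.$$
Also $|y_a-y_b|^2\le32\beta^2(1-q)^2q^{2j-2}$. So there is a convex $16\beta$-smooth interpolant $h_j$, which depends only on $g_j$.

In Section 5.2, replace each term $\beta|w_j-U_jw_{j-1}|^2$ by $h_j(w_{j-1},w_j)$, and set $w_0=c_1$. The instance is admissible. The prescribed gradients reproduce (8) with $c_{p_j}$ in place of $x_j$, so $w_j^*=q^jc_{p_j}$.

Let $J$ be the set of indices $j\in[t+1,k]$ whose table the output party does not own. The codewords are at mutual distance at least $1$, so $|\hat w_j-w_j^*|<q^j/2$ lets that party identify $p_j$. By Lemma 8, this has probability at most $1/8$ for each $j\in J$. By Markov's inequality, with probability at least $3/4$,
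$$|\hat w-w^*|^2\ge\frac18\sum_{j\in J}q^{2j}\ge\frac1{16}\sum_{j=t+2}^kq^{2j}\ge\frac1{32}q^{2t+2}|w^*|^2 .$$
The middle inequality holds because, for each $j\ge t+2$, one of $j-1$ and $j$ lies in $J$. The last inequality is (6). ∎

## 6. Proof of Theorem 3

We build a function all of whose approximate stationary points reveal the pointers. It uses a chain in the spirit of Carmon et al. [26], but two further difficulties arise. First, each party's function must handle every path that party considers possible, and false paths must not create stationary points. Second, on a compact manifold the maximizer is also stationary, so it too must be hard to find.

Take $k=t+2$ and the tables of Lemma 8.

### Step 1: A chain that follows only the true path

A *history of length $j$* is a sequence $a=(a_1,\dots,a_j)\in[M]^j$, with the convention $a_0=1$. It is *consistent for $P$* if $a_i=g_i(a_{i-1})$ for every $i\le j$ whose table $P$ owns. Only the true history $(p_1,\dots,p_j)$ is consistent for both parties.

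Let $m=\lceil8k\log M\rceil$. By (1), a maximal 1-separated subset of $S^{m-1}$ has at least $e^{m/8}\ge M^k$ points. For each $j$, we can therefore assign to the histories $a$ of length $j$ fixed unit vectors $c_a$ at mutual distance at least $1$. Write $c_j^*$ for the vector of the true history of length $j$.

Fix the following smooth functions.

- A radial, radially nonincreasing $b:\mathbb R^m\to[0,1]$, equal to $1$ for $|y|\le1/4$ and to $0$ for $|y|\ge1/3$. Its radial profile does not depend on $m$.
- A function $\tau:\mathbb R\to[-3,3]$ with $0\le\tau'\le1$ and $\tau(s)=s$ on $[-2,2]$.

Put $\Phi=3+\tau$. For $y=(y_1,\dots,y_k)\in(\mathbb R^m)^k$, define
$$u_j(y)=\sum_a b(y_{j-1}-c_a)\,\Phi\big(\langle c_{(a,\,g_j(a_{j-1}))},y_j\rangle\big),\qquad v_j(y)=\sum_{a'}b(y_{j-1}-c_{a'}).$$
Here $a$ ranges over the histories of length $j-1$ that are consistent for the owner of $g_j$, and $a'$ ranges over those consistent for the other party. For $j=1$, only the empty history occurs, and the factor $b(\cdot)$ is read as $1$.

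The owner of $g_j$ knows $u_j$, and the other party knows $v_j$. Bumps for distinct histories have disjoint supports. Hence $0\le u_j+v_j\le7$, and the gradients and Hessians of $u_j,v_j$ have norm at most $K$. For the same reason,
$$u_jv_j=b(y_{j-1}-c^*_{j-1})^2\,\Phi(\langle c_j^*,y_j\rangle).$$
Define $\Psi(y)=\frac12|y|^2-\sum_ju_jv_j$.

**Claim 1.** If $|\nabla\Psi(y)|\le1/4$, then $|y_j-c_j^*|\le1/4$ for all $j$.

*Proof.* Use induction on $j$. The induction hypothesis, or the convention for $j=1$, gives $b(y_{j-1}-c_{j-1}^*)=1$. Thus
$$\nabla_{y_j}\Psi=y_j-\tau'(\langle c_j^*,y_j\rangle)\,c_j^*+\lambda\,(y_j-c_j^*).$$
The last term comes from $-u_{j+1}v_{j+1}$ and is absent when $j=k$. Since $b$ is radially nonincreasing and $\Phi\ge0$, we have $\lambda\ge0$. Moreover, $\lambda=0$ when $|y_j-c_j^*|\ge1/3$.

If $|\langle c_j^*,y_j\rangle|>2$, then $\lambda=0$ and the gradient has norm greater than $1$, a contradiction. Otherwise $\tau'=1$ at this point, and the gradient equals $(1+\lambda)(y_j-c_j^*)$. The claim follows. ∎

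### Step 2: Splitting the products between the parties

Neither party knows $u_jv_j$. We realize these products using auxiliary variables $s\in\mathbb R^k$.

Let $\tilde\tau(s)=4\tau(s/4)$, which is bounded and equals $s$ on $[-8,8]$. For each $j$:

- give the term $\frac12u_j^2-\tilde\tau(s_j)u_j$ to the owner of $g_j$;
- give the term $\frac12v_j^2-\tilde\tau(s_j)v_j$ to the other party.

Let $H_P$ be the sum of $P$'s terms. The hypothesis on $n$ gives $k(m+1)\le n-1$. Regard $(y,s)$ as the first coordinates of $w\in\mathbb R^{n-1}$, and put
$$F(w)=\tfrac12|w|^2+H_A(w)+H_B(w).$$
Each term has bounded value, gradient and Hessian, and each block of variables occurs in a bounded number of terms. Therefore
$$|H_P|\le Kk,\qquad|\nabla H_P|\le K\sqrt k,\qquad\|\nabla^2H_P\|\le K.\tag{9}$$

**Claim 2.** There is an absolute constant $c_0>0$ such that $|\nabla F(w)|\le c_0$ implies $|y_j-c_j^*|\le1/4$ for all $j$.

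*Proof.* We have $\partial F/\partial s_j=s_j-\tilde\tau'(s_j)(u_j+v_j)$. So $|\nabla F|\le1$ forces $|s_j|\le8$ for all $j$. At such points, the gradient of $F$ in $(y,s)$ equals the gradient of
$$\Psi(y)+\tfrac12|s-u(y)-v(y)|^2 .$$
Hence $\nabla\Psi=\nabla_yF+\mathcal J^\top\nabla_sF$, where $\mathcal J$ is the Jacobian of $u+v$. This matrix is block bidiagonal with bounded blocks, so $\|\mathcal J\|\le K$. Take $c_0=1/(4+4K)$ and apply Claim 1. ∎

### Step 3: Passing to the sphere

Write points of $\mathbb R^n$ as $(w,z)\in\mathbb R^{n-1}\times\mathbb R$. Choose coordinates so that the first column of $X_0$ is $(0,1)$.

Fix smooth functions $\zeta:\mathbb R\to\mathbb R$ and $\chi:\mathbb R\to[-1,1]$ such that $\zeta'<0$ everywhere and
$$\zeta(z)=-z|z|/2,\qquad\chi(z)=\operatorname{sign}z\qquad\text{for }|z|\ge1/2 .$$
Let $R^2=K_1kL/\Delta$, where $K_1\ge1$ is a large constant. Define
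$$h_P(w)=\frac{H_P(Rw)}{R^2},\qquad\psi_P(w,z)=\zeta(z)+2\chi(z)h_P(w),\qquad\psi=\frac{\psi_A+\psi_B}2 .$$
By (9) and $\Delta\le L$,
$$|h_P|\le\frac{K\Delta}{K_1L},\qquad|\nabla h_P|\le\frac K{\sqrt{K_1}},\qquad\|\nabla^2h_P\|\le K.\tag{10}$$
So there is a constant $K_2\ge1$, independent of $K_1$, that bounds $\|\nabla^2\psi_P\|$ everywhere and $|\nabla\psi_P|$ on the unit sphere.

Let $\nabla_S$ denote the gradient on the sphere. We bound $|\nabla_S\psi|$ from below in two regions.

*The band $|z|\le1/2$.* Here $|\nabla_S\zeta|=|\zeta'(z)|\sqrt{1-z^2}\ge c$. By (10), taking $K_1$ large gives $|\nabla_S\psi|\ge c/2$.

*The caps $|z|>1/2$.* Since $z^2=1-|w|^2$ on the sphere,
$$\psi=\operatorname{sign}(z)\Big(\frac{F(Rw)}{R^2}-\frac12\Big).$$
The tangential part of a vector $(d,0)$ has squared norm $|d|^2-\langle d,w\rangle^2\ge z^2|d|^2$. Thus $|\nabla_S\psi|\ge|\nabla F(Rw)|/(2R)$.

Since $R\ge1$, Claim 2 now gives an absolute constant $c_1>0$ with the following property. From any point of the sphere with $|\nabla_S\psi|\le c_1/R$, rounding the $y$-blocks of $Rw$ to the nearest codewords recovers $p_1,\dots,p_k$.

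### Step 4: Passing to the Stiefel manifold

Set $\varphi_0=0$ and $\varphi_P(X)=(L/K_2)\,\psi_P(Xe_1)$. The smoothness and gradient bounds hold by the choice of $K_2$. On the sphere, $\zeta$ is smallest at $X_0e_1=(0,1)$. By (10), for large $K_1$,
$$f(X_0)-\min_{\mathrm{St}(n,p)} f\le2L\sup|h_A+h_B|\le\Delta .$$

The Euclidean gradient has the form $\nabla f(X)=d\,e_1^\top$. For $X\in\mathrm{St}(n,p)$,
$$|\operatorname{grad}f(X)|^2=|(I-XX^\top)d|^2+\frac12\sum_{i=2}^p\langle Xe_i,d\rangle^2\ge\frac{L^2}{2K_2^2}\,|\nabla_S\psi(Xe_1)|^2 .$$
Consequently, any output with
$$|\operatorname{grad}f(\hat X)|\le\frac{c_1L}{\sqrt2K_2R}=c\sqrt{L\Delta/k}$$
reveals both $p_{t+1}$ and $p_{t+2}$. The output party does not own one of the two corresponding tables. By Lemma 8, such an output has probability at most $1/8$. Since $k\le3t$, the theorem follows. ∎

## 7. Matching upper bounds

These bounds are classical. A vector can be summed over all agents, and the sum broadcast, in $O(\operatorname{diam})$ rounds along a breadth-first tree. On the complete graph one round suffices. Any centralized gradient method can therefore be run at this cost per iteration.

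**PCA.** Start from a shared random unit vector $z$. With probability at least $2/3$, $|\langle z,v\rangle|\ge c/\sqrt n$. Apply the Chebyshev polynomial $\mathsf T_k(Q/(1-\gamma))$ to $z$ by its three-term recurrence. This multiplies the $v$-component by at least $\frac12e^{k\sqrt\gamma}$ and enlarges no other eigencomponent. So $k=O(\gamma^{-1/2}\log(n/\varepsilon))$ iterations suffice.

A rounding error in the recurrence is multiplied by a Chebyshev polynomial of the second kind, of norm at most $(k+1)e^{2k\sqrt\gamma}$. Hence $O(\log(Nn/(\gamma\varepsilon)))$ bits per coordinate suffice.

**Strongly convex problems.** Accelerated gradient descent needs $O(\sqrt\kappa\log(1/\varepsilon))$ iterations. For quadratics, $k$ steps of Chebyshev iteration from zero give error at most $2q(\kappa)^k|w^*|$. For data of bounded magnitude, logarithmically many bits per coordinate suffice; see [27] for acceleration with gradient errors.

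**Stiefel manifold.** For the class in Theorem 3, Riemannian gradient descent with the polar retraction needs $O(1+L\Delta/\varepsilon^2)$ iterations [28]. Gradient errors of norm at most $\varepsilon/4$ affect only the constant. So $O(\log(2+NnL/\varepsilon))$ bits per coordinate suffice.

Taking $V_A,V_B$ to be the endpoints of a diameter, these methods match Theorems 1–3 up to constant factors on every graph, for small $\varepsilon$ and sufficiently large $n$. In the strongly convex case this statement assumes $\kappa\ge2$.
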